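\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Lip}{Lip}
\title[Yau's embedding question in $L^p$]{A positive answer to Yau's
mean-curvature embedding question in $L^p$}
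\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42; Secondary 53C21, 53C23}
\keywords{Isometric embeddings, Ricci curvature, mean curvature,
harmonic coordinates}
\begin{document}
\begin{abstract}
Yau asked whether Ricci curvature bounds allow a complete manifold to be
embedded isometrically in Euclidean space with bounded mean curvature.
Cheng has shown that they do not. We prove that the answer is positive for
$L^p$ norms on unit balls, and we determine the critical exponents. Under
Yau's original hypotheses every finite $p$ is allowed. For noncollapsed
manifolds the exact range is $p<2$ under a lower Ricci bound and, in
dimension at least four, $p<4$ under a two-sided bound. Under a lower Ricci
bound alone the critical exponent is one. These results follow from
matching upper and lower estimates for the mean curvature in terms of the
scalar curvature and the volume radius. The embeddings are smooth, and the
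target dimension depends only on the dimension of the manifold.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

Nash's theorem \cite{Nash1956} realizes a Riemannian manifold inside
Euclidean space, with no estimate of how much it has to be bent. Yau's
Problem~52 asks for an isometric embedding with bounded mean curvature when
the manifold is complete, has bounded Ricci curvature, and has positive
injectivity radius \cite[p.~681]{Yau1982}. A later version assumes only a
lower Ricci bound \cite[pp.~244--245]{Yau2000}. Cheng gave counterexamples
with unbounded Weyl curvature \cite{ChengA}, and also with bounded sectional
curvature \cite{ChengB}. We determine how much control of the mean
curvature a Ricci bound does give.

Manifolds are smooth, connected, without boundary, and of dimension
$n\ge2$. For an isometric immersion $F:(M^n,g)\to\R^N$, the second
fundamental form is $A=\nabla^2F$ and the mean curvature vector is
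$H=n^{-1}\tr_gA$. Geodesic balls are written $B(x,r)$, and $\omega_n$ is the
volume of the Euclidean unit ball. For $0<\delta<1/4$, the \emph{volume
radius} $r_\delta(x)$ is the largest $r\le\delta$ such that
\[
 \Vol B(y,s)\ge(1-\delta)\omega_ns^n
 \qquad\text{whenever } d(x,y)+s\le r.
\]
It is a positive $1$-Lipschitz function.

\begin{theorem}\label{thm:main}
There is an integer $N=N(n)$, and for $0<p<\bar p<\infty$ there are positive
constants $\delta,C$ depending only on $n,p,\bar p$, with the following
properties. Let $(M^n,g)$ be complete with $\Ric\ge-(n-1)$.
\begin{enumerate}
\item There is a smooth isometric embedding $F:M\to\R^N$ such that, for all
$x\in M$,
\begin{equation}\label{eq:upper}
 \int_{B(x,1)}|A|^p\le
 C\int_{B(x,2)}\bigl(r_\delta^{-p}+|\Scal|^{\bar p/2}\bigr).
\end{equation}
If $p<2$, the scalar curvature term can be omitted.
\item If $p>1$, every $C^2$ isometric immersion of $M$ into any Euclidean
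space satisfies, for all $x\in M$,
\begin{equation}\label{eq:lower}
 \int_{B(x,1)}\bigl(r_\delta^{-p}+|\Scal|^{p/2}\bigr)
 \le C\int_{B(x,2)}\bigl(1+|H|^p\bigr).
\end{equation}
\end{enumerate}
\end{theorem}

In particular, for $1<p<2$ an isometric embedding with
$\sup_x\int_{B(x,1)}|H|^p<\infty$ exists if and only if
$\sup_x\int_{B(x,1)}r_\delta^{-p}<\infty$. When the scalar curvature is
bounded, this criterion holds for all $1<p<\infty$.

\begin{corollary}\label{cor:main}
Let $(M^n,g)$ be complete and $p>0$. Assume one of the following, with
$v,i_0>0$.
\begin{enumerate}
\item[(a)] $\Ric\ge-(n-1)$ and $p<1$.
\item[(b)] $\Ric\ge-(n-1)$, all unit balls have volume at least $v$, and
$p<2$.
\item[(c)] $|\Ric|\le n-1$, all unit balls have volume at least $v$, and
$p<4$.
\item[(d)] $|\Ric|\le n-1$, $\inj(M,g)\ge i_0$, and $p<\infty$.
\end{enumerate}
Then $M$ has a smooth isometric embedding into $\R^{N(n)}$ with
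\begin{equation}\label{eq:uniform}
 \sup_{x\in M}\int_{B(x,1)}\bigl(|H|^p+|A|^p\bigr)\le C,
\end{equation}
where $C$ depends only on $n,p$ and, where they occur, on $v$ or $i_0$.
\end{corollary}

\begin{remark}
The four exponents cannot be raised. The estimate fails for $p>1$ in~(a),
for $p=2$ in~(b), and for $p=4$ in~(c) when $n\ge4$; see
Proposition~\ref{prop:sharp}. Case~(d) is the setting of Problem~52, and
Cheng's examples exclude $p=\infty$. We do not decide the endpoint $p=1$
in~(a), or whether $\bar p=p$ is allowed in \eqref{eq:upper} for $p\ge2$.
The embeddings depend on $p$ and need not be proper.
\end{remark}

A lower Ricci bound gives no uniform modulus of continuity for the metric in
harmonic coordinates, even on an almost Euclidean ball. The perturbation
theory of Nash and G\"unther, on the other hand, needs more than two
derivatives. We bridge this gap in three steps.

First, the inverse metric in harmonic coordinates is almost subharmonic.
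Section~\ref{sec:taylor} deduces that, off a set of volume
$O(\lambda^{-2})$, the metric is touched from below by paraboloids of
opening about $\lambda^2$. An almost monotonicity formula for the Bochner
density limits how far the metric can rise above these paraboloids.
Second, Section~\ref{sec:nash} proves a Nash theorem with exactly two
derivatives, at the cost of a nonnegative remainder supported on a very
small set. Third, Section~\ref{sec:local} writes the metric as a sum of
nonnegative, nearly isotropic tensors with growing second derivatives and
supports of decaying measure. These are realized one after another in a
fixed Euclidean space, and each remainder is carried to the next step.
Section~\ref{sec:global} assembles the embedding.
Section~\ref{sec:consequences} contains the proof of
Corollary~\ref{cor:main}, the sharpness examples, and an application to
Ricci limit spaces.

Earlier embedding theorems under lower Ricci bounds use heat kernels and
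give almost isometric maps. They go back to B\'erard, Besson and Gallot
\cite{BBG}; see Portegies \cite{Portegies} and Ambrosio, Honda, Portegies
and Tewodrose \cite{AHPT}. Honda \cite{Honda} studies the consequences of
having an exactly isometric map with bounded Laplacian on a singular space.
The closest existence theorem is that of Petrunin \cite{Petrunin}, who
applies G\"unther's theorem in uniform charts to obtain bounded normal
curvatures. His argument requires uniform $C^{2,\alpha}$ control of the
metric.

On the intrinsic side we use the theory of Cheeger and Colding
\cite{CC96,CC97}, the codimension four theorem of Cheeger and Naber
\cite{CN15}, and the transformation theorem of Cheeger, Jiang and Naber
\cite{CJN}. Since $|\Rm|\le2|A|^2$, the estimate \eqref{eq:uniform} includes
an $L^{p/2}$ bound for the full curvature tensor. In case~(c) that bound is
due to \cite{CN15}, and its endpoint to Jiang and Naber \cite{JN}. For
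integral bounds on the scalar curvature in case~(b), see the recent preprint
\cite{ScalPre}, which is not used here. Curvature bounds do not by
themselves produce embeddings, as \cite{ChengB} shows.

\section{The lower bound from the Gauss equation}
\label{sec:gauss}

Constants $C$ may depend on $n$ and on the exponents that have been fixed.
The letters $c,c_0,c_1$ denote exponents that depend \emph{only} on $n$.
The symbol $\fint$ denotes an average. We write $\cM$ for the centered
maximal function, and $\cM_t$ for its restriction to radii at most $t$.

The Gauss equation gives $\Scal=n^2|H|^2-|A|^2$, also for $C^2$ immersions
\cite[Section~2]{ChengA}. If $\Ric\ge-(n-1)$, it follows that
\begin{equation}\label{eq:gauss}
 n|H|^2\le|A|^2\le n^2(1+|H|^2),\qquad |\Scal|\le n^2(1+|H|^2).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The argument works for every $\delta$. We claim that, for some
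$\eta=\eta(n,\delta)\in(0,\delta)$,
\[
 r\le\eta,\quad r\fint_{B(x,r)}|A|\le\eta
 \qquad\Longrightarrow\qquad r_\delta(x)\ge r/100.
\]
Rescale so that $r=1$. Let $\Pi$ be the orthogonal projection onto the
tangent plane of the immersion. In the Hilbert--Schmidt norm
$|\nabla\Pi|\le2|A|$. The segment inequality \cite{CC96} therefore gives a
point $y$ with $\fint_{B(x,1/2)}|\Pi-\Pi(y)|\le C\eta$. Let
$w^1,\dots,w^n$ be the components of $F$ in an orthonormal basis of the
tangent plane at $y$. They are $1$-Lipschitz, and
\[
 \fint_{B(x,1/2)}\bigl(|\langle\nabla w^i,\nabla w^j\rangle-\delta^{ij}|
 +|\Delta w|\bigr)\le C\eta.
\]
Integration by parts shows that the harmonic replacement $\bar w$ on this
ball satisfies $\fint|\nabla(w-\bar w)|^2\le C\eta$. Thus $\bar w$ is an
almost splitting map with $n$ components, while $\Ric\ge-(n-1)\eta^2$. As
$\eta\to0$, the ball $B(x,1/20)$ becomes Gromov--Hausdorff close to a
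Euclidean ball \cite{CC96,CN15}. Volume convergence \cite{Colding} and the
Bishop--Gromov inequality prove the claim.

Taking $r=\eta/(1+\cM_1|A|(x))$ gives $r_\delta^{-1}\le C(1+\cM_1|A|)$.
The maximal inequality and \eqref{eq:gauss} now give \eqref{eq:lower}.
\end{proof}

\section{A one-sided Taylor estimate in harmonic coordinates}
\label{sec:taylor}

Euclidean balls are written $\B(x,r)$, and $\B_r=\B(0,r)$. The symbol $D$
denotes coordinate derivatives, and
\[
 R_xv(y)=v(y)-v(x)-Dv(x)(y-x)
\]
is the first-order Taylor remainder.

Let $\rho\ge0$ be $1$-Lipschitz. A \emph{Whitney cover for $\rho$} is a
family of balls $B_i$, with centers $x_i$ and radii $\rho_i=\rho(x_i)/100$,
such that the balls $\frac12B_i$ cover $\{\rho>0\}$ and each $4B_i$ meets at
most $C(n)$ of the balls $4B_l$. It comes with functions
$\varphi_i\in C_c^\infty(B_i)$ such that $\sum\varphi_i^2=1$ on $\{\rho>0\}$
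and $|D^k\varphi_i|\le C_k\rho_i^{-k}$. If $|D^kz|\le t\rho^{2-k}$ on
$\{\rho>0\}$ for $k\le2$, then $z$ extends by zero to a $C^{1,1}$ function.
In particular,
\[
 [\rho^2]:=\sum_i\varphi_i^2\rho(x_i)^2\quad\text{satisfies}\quad
 \tfrac12\rho^2\le[\rho^2]\le2\rho^2,\qquad
 |D^k[\rho^2]|\le C\rho^{2-k}\quad(k\le2).
\]

Throughout this section $M$ is complete with $\Ric\ge-n$, and a ball
$B(o,r)$ with $r\le\delta$ has volume at least $(1-2\delta)\omega_nr^n$.
We rescale the metric so that this ball has radius $1/\delta$. Then
$\Ric\ge-n\delta^4\ge-1$.

For a map $w$ into $\R^n$, put
$a_w=(\langle\nabla w^i,\nabla w^j\rangle)$. A harmonic map $w$ is
\emph{$\varepsilon$-normalized} on $B(x,r)$ if, on that ball,
\[
 \|\dd w\|\le2,\qquad
 \fint\bigl(|a_w-I|+r^2|\nabla^2w|^2\bigr)\le\varepsilon,\qquad
 \bigl||w(y)-w(z)|-d(y,z)\bigr|\le\varepsilon r.
\]
We use the following facts from \cite{CC96,CC97} and
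\cite[Theorems~7.2 and~7.10]{CJN}. Given $\varepsilon>0$, let $\delta$ be
small enough. Then there is a harmonic map $u:B(o,40)\to\R^n$, with
$u(o)=0$, which is a diffeomorphism onto its image. For $x\in B(o,30)$ and
$0<r\le10$, the ball $B(x,r)$ has volume comparable to $r^n$, and there is
an invertible matrix $T_{x,r}$ such that $T_{x,r}u$ is
$\varepsilon$-normalized on it. One may take $T_{x,r}=I$ for $r\ge1$.
Comparing the averaged Gram matrices at consecutive scales gives
\begin{equation}\label{eq:T}
 \|T_{x,s}T_{x,r}^{-1}\|\le2(r/s)^{C\varepsilon}\quad(s\le r),
 \qquad \|T_{x,r}^{-1}\|\le C.
\end{equation}

We identify points with their $u$-coordinates. Since $u$ is open and almost
preserves distances, its image contains $\B_9$. Write $a=a_u$,
$g=a^{-1}$ and $J=\sqrt{\det g}$. Then $a\le4I$, $\dd\Vol=J\,\dd y$ with
$J\ge2^{-n}$, and $\Delta=a^{ij}\partial_i\partial_j$. In particular,
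affine functions of the coordinates are harmonic. No uniform upper bound
for $g$ is available. Integrals over geodesic balls use $\dd\Vol$, and
integrals over Euclidean balls use $\dd y$.

Bochner's formula gives the matrix inequality
\[
 \mathsf B:=\Delta a+2a\ge2\bigl(\langle\nabla^2u^i,\nabla^2u^j\rangle\bigr)
 \ge0.
\]
We call $\mu=1+\tr\mathsf B$ the Bochner density. It satisfies
$|\nabla^2u|^2\le\mu$ and $|\Delta a|+|\nabla a|^2\le C\mu$.

The mean value inequality, the Cheng--Yau gradient estimate and the upper
bound for the Green function \cite{Li} give the usual potential estimates
on the balls above:
\begin{align}
 z(y)&\le C\fint_{B(y,r)}|z|
   +C\int_0^rs\fint_{B(y,s)}(\Delta z)_-\,\dd s,\label{eq:pot}\\
 |z(y)|+r|\nabla z(y)|&\le C\fint_{B(y,r)}|z|+Cr^2\cM_r|\Delta z|(y).
 \label{eq:potgrad}
\end{align}

Fix $\bar p\ge2$ and $0<\alpha<1/10$. The numbers $\varepsilon$ and
$\delta$ will be small in terms of $n,\bar p,\alpha$. Constants in this
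section do not depend on $\varepsilon$ or $\delta$.

\begin{lemma}\label{lem:energy}
Put $\cE=\int_{B(o,20)}\mu^{\bar p/2}$. Then $\cE\le C$ if $\bar p=2$, and
$\cE\le C+C\int_{B(o,30)}|\Scal|^{\bar p/2}$ if $\bar p>2$.
\end{lemma}

\begin{proof}
For $\bar p=2$, integrate $\mu$ against a cutoff with bounded Laplacian
\cite[Theorem~6.33]{CC96}.

Let $\bar p>2$. The tensor
$\Gamma=\sum_k\nabla^2u^k\otimes\partial/\partial u^k$ is unchanged by
linear changes of $u$. Put $\nu=|\Gamma|_g^2+|\Ric|_g$. For $x\in B(o,25)$
and $0<t\le1$, take
$r=\min\{t,(\varepsilon/\cM_t\nu(x))^{1/2}\}$ and $w=T_{x,r}u$.
Since $\nabla^2w=\dd w(\Gamma)$, we have $|\Delta a_w|\le C\nu$ on
$B(x,r)$. Hence \eqref{eq:potgrad} gives
$|a_w(x)-I|+r|\nabla a_w(x)|\le C\varepsilon$. The formula for the
Christoffel symbols in the coordinates $w$ yields
\[
 |\Gamma(x)|^2\le C\varepsilon^2r^{-2}\le C\varepsilon\cM_t\nu(x)+Ct^{-2}.
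\]
For small $\varepsilon$ and $R\le22$, the maximal inequality in
$L^{\bar p/2}$ therefore gives
\[
 \|\nu\|_{B(o,R)}\le\tfrac18\|\nu\|_{B(o,R+t)}+Ct^{-2}+\|\Ric\|_{B(o,30)}.
\]
Iterate from $R=20$ with $t=1,\frac12,\frac14,\dots$. The final term tends
to zero because $\nu$ is bounded on $B(o,22)$. The lemma follows from
$\mu\le C(1+\nu)$ and $|\Ric|\le C(1+|\Scal|)$.
\end{proof}

The next lemma is a linearized form of the Bishop--Gromov inequality. Its
proof is modeled on monotonicity formulas for divergence-free stress
tensors.

\begin{lemma}\label{lem:monotone}
For $x\in B(o,20)$ and $0<s\le r\le1$,
\[
 s^2\fint_{B(x,s)}\mu\le
 C\|T_{x,r}\|^2\Bigl(\frac rs\Bigr)^\alpha r^2\fint_{B(x,r)}\mu.
\]
\end{lemma}

\begin{proof}
This is immediate for $n=2$, so let $n\ge3$. Put
\[
 m(r)=r^2+r^2\fint_{B(x,r)}\tr\bigl(T_{x,r}\mathsf BT_{x,r}^{\mathsf T}\bigr).
\]
We show that $m(\tau r)\le C(n)m(r)$ for each fixed $\tau<1/20$, provided
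$\varepsilon$ is small in terms of $\tau$. Choosing $\tau$ with
$C(n)\le\tau^{-\alpha}$ and iterating then proves the lemma. Constants in
this proof are independent of $\tau$ and $\alpha$.

Write $m=m(r)$, rescale $B(x,r)$ to a unit ball, and let $w$ be its
normalized coordinates with $w(x)=0$. On this ball
\[
 \Delta a_w\ge-CmI,\qquad
 \int\bigl(|\Delta a_w|+|\nabla a_w|^2\bigr)\le Cm,\qquad
 \int|\nabla a_w|^2\le C\varepsilon.
\]
Write $a_w=a'+a''$, where $a'$ is harmonic and $a''$ has zero boundary
values. Then $\|\nabla a''\|_2^2\le Cm$ and
$\|a''\|_1\le C\min\{m,\sqrt\varepsilon\}$. Nash's inequality
$\|a''\|_2^{2+4/n}\le C\|\nabla a''\|_2^2\|a''\|_1^{4/n}$ gives
$\|a''\|_2^2\le C\varepsilon^{1/(n+2)}m$. On the half ball
$|\nabla a'|\le C\sqrt m$ and $|a'-I|\le C\sqrt\varepsilon$. After a linear
change of $w$ within $C\sqrt\varepsilon$ of the identity, we may assume
$a'(x)=I$. The tensor $k=a_w-I$ then satisfies
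\begin{equation}\label{eq:k}
 \int_{B(x,1/2)}\frac{|k|^2}{(\tau+|w|)^n}
 \le Cm+C\tau^{-n}\varepsilon^{1/(n+2)}m\le Cm.
\end{equation}

Now use $w$ as coordinates, with flat Laplacian $\Delta_0$. Let $\Phi$ be
the radial function with $D\Phi=\phi(|w|)w$, where
$\phi(t)=\chi(t)(t^2+\tau^2)^{1-n/2}$ and the cutoff $\chi$ equals one for
$t\le1/8$ and zero for $t\ge1/4$. Put $\Psi=\Delta_0\Phi$ and
$S=\frac12\Psi I-D^2\Phi$. For $t=|w|\le1/8$,
\begin{equation}\label{eq:S}
 S=\tfrac12\bigl((n-2)\phi+t\phi'\bigr)I-\frac{\phi'}t\,w\otimes w
 \ge\frac{(n-2)\tau^2}{2(t^2+\tau^2)^{n/2}}\,I.
\end{equation}
Everywhere $|D^lS|\le C(\tau+|w|)^{2-n-l}$ for $l\le2$. Integration by
parts, the identity $\Delta=\Delta_0+k:D^2$, and \eqref{eq:k} give
\begin{equation}\label{eq:bianchi}
 \int S:\Delta a_w\,\dd\Vol
 =\int\bigl(\tfrac12(\tr k)\Delta_0\Psi-k:D^2\Psi\bigr)\dd\Vol+O(m).
\end{equation}
Since $\dd w=\sqrt{\det(I+k)}\,\dd\Vol$ as measures, we also have
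\begin{align*}
 0&=\int\Delta\Psi\,\dd\Vol=\int(\Delta_0\Psi+k:D^2\Psi)\,\dd\Vol,\\
 0&=\int\Delta_0\Psi\,\dd w
   =\int(1+\tfrac12\tr k)\Delta_0\Psi\,\dd\Vol+O(m).
\end{align*}
Subtracting shows that \eqref{eq:bianchi} is $O(m)$. The region
$|w|\ge1/8$ contributes $O(m)$ to its left side, and $\int|S|\le C$. Hence
\eqref{eq:S} and $\Delta a_w\ge-CmI$ imply
$\tau^{2-n}\int_{B(x,\tau)}|\Delta a_w|\le Cm$. With \eqref{eq:T} this is
the required estimate.
\end{proof}

Let $\psi$ be a smooth function supported in $B(o,1/2)$ with
\begin{equation}\label{eq:psi}
 0\le\psi\le1,\qquad \Lip\sqrt\psi+|\Delta\psi|\le C(n).
\end{equation}
For $\lambda\ge\lambda_0(n,\bar p,\alpha)$, with $\lambda_0$ large, consider
the closed set
\[
 K'_\lambda=\{x\in\overline{\B}_5:\cM_{10}\mu(x)\le\lambda^2\}.
\]
Here the maximal function is the intrinsic one. The complement of
$K'_\lambda$ in $\B_5$ has volume at most
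$C\min\{\lambda^{-2},\cE\lambda^{-\bar p}\}$. In the rest of this section,
$X\lesssim Y$ means $X\le C\lambda^{c\alpha}Y$, and $v$ denotes either
$\psi$ or an entry of $a$. Thus $|v|\le C$ and $|\Delta v|\le C\mu$.

\begin{lemma}\label{lem:quadratic}
Let $x\in K'_\lambda$. Then $|g(x)|\lesssim1$, $\|T_{x,r}\|\lesssim1$ for
all $r$, and $d(x,y)\lesssim|x-y|$ for $y\in B(x,5)$. Also
$|a(x)-a(y)|\lesssim\lambda|x-y|$ for $y\in K'_\lambda$. For $0<r\le2$ there
is a polynomial $Q$ of degree at most two, equal to zero if
$r\ge1/\lambda$, such that
\begin{equation}\label{eq:Q}
 a(x):D^2Q=0,\qquad |D^2Q|\lesssim\lambda/r,\qquad
 \fint_{B(x,r)}|v-Q|\lesssim\lambda^2r^2.
\end{equation}
\end{lemma}

\begin{proof}
The Poincar\'e inequality, summed over dyadic scales, gives
$\fint_{B(x,r)}|a-a(x)|\le C\lambda r$. Put $r_0=\lambda^{-1-4\alpha}$.
By \eqref{eq:T}, the average of $a$ on $B(x,r_0)$ is at least
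$C^{-1}r_0^{2\alpha}I$. Since $\lambda r_0^{1-2\alpha}\to0$ as
$\lambda\to\infty$, the same lower bound holds for $a(x)$. Moreover,
$w=a(x)^{-1/2}(u-u(x))$ satisfies
\begin{equation}\label{eq:frozen}
 \fint_{B(x,r)}|a_w-I|\le\varepsilon r/r_0\qquad(r\le r_0).
\end{equation}
So $T_{x,r}a(x)^{1/2}$ is within $C\varepsilon$ of an orthogonal matrix,
and $w$ is $C\varepsilon$-normalized on these balls, with $\|\dd w\|\le3$.
For $r\ge r_0$ use \eqref{eq:T}. This proves the bounds for $g(x)$ and
$T_{x,r}$. Normalization on $B(x,2d(x,y))$ then gives the distance bound,
and the Poincar\'e estimate at both points gives the bound for $a(x)-a(y)$.

We obtain $Q$ by a Campanato iteration, as in \cite{Caffarelli}. There is
$\tau=\tau(n)<1/4$ with the following property for small $\varepsilon$. On a
normalized unit ball, each smooth $z$ admits a flat harmonic polynomial $P$
of degree at most two with
\[
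 \fint_{B(x,\tau)}|z-P(w)|\le\frac{\tau^2}2\fint|z|+C\fint|\Delta z|,
 \qquad |D^2P|\le C\fint(|z|+|\Delta z|).
\]
Indeed, $z$ differs from its harmonic replacement by at most
$C\|\Delta z\|_1$ in $L^1$. As $\varepsilon\to0$, harmonic functions bounded
in $L^1$ subconverge locally uniformly to Euclidean harmonic functions, and
these have second-order Taylor remainder $O(\tau^3)$.

Start with $Q_0=0$ and apply this to $v-Q_k$ on $B(x,r_k)$, where
$r_k=\tau^kr_0$. Put $e_k=r_k^{-2}\fint_{B(x,r_k)}|v-Q_k|$ and
$n_k=|D_w^2Q_k|$. By \eqref{eq:frozen}, the average of $|\Delta(v-Q_k)|$ is
at most $C(r_0^{-2}+\tau^kn_k)$. Therefore
\[
 e_{k+1}\le\tfrac12e_k+C(r_0^{-2}+\tau^kn_k),\qquad
 n_{k+1}\le n_k+C(e_k+r_0^{-2}+\tau^kn_k).
\]
The quantity $y_k=n_k+2Ce_k$ satisfies
$y_{k+1}\le(1+C'\tau^k)y_k+C'r_0^{-2}$. Hence $n_k\le C(k+1)r_0^{-2}$, and
then $e_k\le Cr_0^{-2}$. This proves \eqref{eq:Q} for $r\le r_0$. For
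$r>r_0$ take $Q=0$.
\end{proof}

For $x\in K'_\lambda$ and $r\le1$, the ball $\B(x,r)$ lies in some
$B(x,r')$ with $r\le r'\lesssim r$ and $r'\le2$. Let $Q_{x,r}$ be the
polynomial belonging to $r'$. It satisfies \eqref{eq:Q} both on $B(x,r)$
and on $\B(x,r)$.

We regard $G=\psi g$ as a smooth tensor on $\R^n$ supported in $\B_1$.

\begin{proposition}\label{prop:taylor}
Let $\beta>0$, and let $\delta$ and $1/\lambda_0$ be small in terms of
$n,\bar p,\beta$. There is a $1$-Lipschitz function $\sigma_0\ge0$ on $\R^n$
with $G\ge\sigma_0^2I$, and for $\lambda\ge\lambda_0$ there are closed sets
$K_\lambda\supset\R^n\setminus\B_2$, with the following properties. One has
$\Vol(\B_2\setminus K_\lambda)\le C\cE\lambda^{-\bar p}$, and
$K_\lambda=\R^n$ for $\lambda$ large depending on the metric. For
$x\in K_\lambda$:
\begin{enumerate}
\item[(i)] $|G(x)|\le\lambda^\beta\sigma_0(x)^2\le\lambda^\beta$;
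\item[(ii)] $R_xG(y)\ge-\lambda^{2+\beta}|y-x|^2I$ for every $y$;
\item[(iii)] $\bigl(\fint_{\B(x,r)}|R_xG|^{1/3}\bigr)^3\le\lambda^{2+\beta}r^2$
for every $r>0$;
\item[(iv)] $|R_xG(y)|\le\Lambda^\beta\lambda^2|y-x|^2$ whenever
$\Lambda\ge\lambda$ and $y\in K_\Lambda$;
\item[(v)] if $x\in\B_2$, then $J(x)\le\lambda^\beta$ and
$|\nabla^2u(x)|\le\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove the estimates with factors $C\lambda^{c\alpha}$ or
$C\Lambda^{c\alpha}$, and then take $\alpha$ small in terms of $\beta$.

\emph{Step 1: the sets.} Let $\rho$ be the Euclidean distance to
$K'_\lambda$. For large $\lambda_0$, we have $\rho\le1/100$ on $\B_5$. Take
a Whitney cover for $\rho$, and let $y_i\in K'_\lambda$ be nearest to $x_i$.
On $\B_4\setminus K'_\lambda$ set
\[
 \tilde v=\sum_i\varphi_i^2Q_i,\qquad
 \tilde a=\sum_i\varphi_i^2a(y_i),\qquad Q_i=Q_{y_i,2\rho(x_i)},
\]
and on $K'_\lambda$ set $\tilde v=v$, $\tilde a=a$.
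Lemma~\ref{lem:quadratic} gives $|\tilde a^{-1}|\lesssim1$ and
$\Lip\tilde a\lesssim\lambda$. It also gives
$\fint_{4B_i}|v-Q_i|\lesssim\lambda^2\rho_i^2$. All norms on quadratic
polynomials are equivalent, so $|\tilde v|\lesssim1$ and
$|D^k(\tilde v-Q_i)|\lesssim\lambda^2\rho_i^{2-k}$ on $B_i$ for $k\le2$.
On $B_i$ we have in addition
\[
 |\tilde a:D^2Q_i|=|(\tilde a-a(y_i)):D^2Q_i|
 \lesssim\lambda\rho_i\cdot\lambda/\rho_i.
\]
Comparing $Q_i$ with a Taylor polynomial of the smooth function $v$ shows
that $D^k(\tilde v-v)=O(\rho^{2-k})$, with a constant depending on $v$.
Thus $\tilde v$ is $C^{1,1}$ and has the same $1$-jet as $v$ on
$K'_\lambda$. Almost everywhere on that set
$\tilde a:D^2\tilde v=\Delta v$. Altogether
$|\tilde a:D^2\tilde v|\lesssim\lambda^2$ on $\B_4$.

On balls of radius $C^{-1}\lambda^{-1-c\alpha}$, a linear change of
variables makes $\tilde a:D^2$ a small perturbation of the Laplacian. The
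Calder\'on--Zygmund estimate on these balls gives
$\|D^2\tilde v\|_{L^q(\B_3)}\le C_q\lambda^{2+c\alpha}$ for every finite
$q$, with $c$ independent of $q$. Let $K_\lambda$ consist of
$\R^n\setminus\B_2$ and those points of $K'_\lambda\cap\B_2$ at which the
Euclidean maximal function satisfies
$\cM_1|D^2\tilde v|\le\lambda^{2+(c+1)\alpha}$ for each choice of $v$.
The discarded part of $K'_\lambda$ has Lebesgue measure at most
$C\lambda^{-q\alpha}$, and $J\lesssim1$ there. A large $q$ gives the volume
bound. For large $\lambda$ we have $\tilde v=v$ and $K_\lambda=\R^n$.
Property (v) holds on all of $K'_\lambda$.

\emph{Step 2: remainders of $a$ and $\psi$.} Let $x\in K_\lambda\cap\B_2$
and $r\le1$. The maximal function bound gives
$\fint_{\B(x,r)}|R_x\tilde v|\lesssim\lambda^2r^2$. Summation over Whitney
balls gives the same bound for $|v-\tilde v|$. Hence the first-order Taylor
polynomial of $v$ at $x$ differs from $Q_{x,r}$ by $\lesssim\lambda^2r^2$ on
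$\B(x,2r)\supset B(x,r)$. We conclude that
\begin{equation}\label{eq:avg}
 \fint_{\B(x,r)}|R_xv|+\fint_{B(x,r)}|R_xv|\lesssim\lambda^2r^2,
 \qquad |Dv(x)|\lesssim\lambda,
\end{equation}
the last bound by taking $r=1/\lambda$.

Let $|y-x|\le1/10$ and $r=d(x,y)$. Affine functions are harmonic, so
$\Delta R_xa=\Delta a\ge-8I$. Apply \eqref{eq:pot} to $R_xa(\xi,\xi)$ for
unit vectors $\xi$. This gives
\begin{equation}\label{eq:onesided}
 R_xa(y)\le C\lambda^{2+c\alpha}|y-x|^2I.
\end{equation}
Suppose also that $y\in K'_\Lambda$ with $\Lambda\ge\lambda$. The definition
of this set and Lemmas~\ref{lem:monotone} and~\ref{lem:quadratic} give
\[
 s^2\fint_{B(y,s)}\mu\le
 \min\bigl\{\Lambda^2s^2,\ C\Lambda^{c\alpha}(r/s)^\alpha\lambda^2r^2\bigr\}
 \qquad(s\le r).
\]
Apply \eqref{eq:pot} to $\pm R_xv$ and split the integral at
$s=r\lambda/\Lambda$. We obtain
\begin{equation}\label{eq:drift}
 |R_xv(y)|\le C\Lambda^{c\alpha}\lambda^2|y-x|^2.
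\end{equation}

\emph{Step 3: remainders of $G$.} With $k=a(y)-a(x)$, one has
\begin{align*}
 R_xg(y)&=-g(x)R_xa(y)g(x)+g(x)k\,g(y)\,k\,g(x),\\
 R_xG(y)&=\psi(y)R_xg(y)+R_x\psi(y)g(x)+(\psi(y)-\psi(x))Dg(x)(y-x).
\end{align*}
Since $\Delta\psi$ is bounded, \eqref{eq:pot} and \eqref{eq:avg} give
$|R_x\psi(y)|\lesssim\lambda^2|y-x|^2$. The term quadratic in $k$ is
nonnegative, so \eqref{eq:onesided} proves (ii). As $k$ is bounded,
$|k|^2\lesssim|R_xa(y)|+\lambda^2|y-x|^2$. Hence
\[
 |R_xG(y)|\lesssim|g(y)|\bigl(|R_xa(y)|+\lambda^2|y-x|^2\bigr).
\]
Now (iv) follows from \eqref{eq:drift}; if $y\notin\B_2$, then $G$ vanishes
near both points. Property (iii) follows from \eqref{eq:avg} and H\"older's
inequality, because $|g|^{1/2}\le CJ$ and $\fint_{\B(x,r)}J\lesssim1$.

This treats $x\in\B_2$ and distances up to $1/10$. The remaining cases
follow from $G\ge0$, $\int|G|^{1/2}\dd y\le C$, and the bounds
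$|G|\lesssim1$, $|DG|\lesssim\lambda$ on $K_\lambda$. Finally, put
$\sigma_0(x)=\frac12\inf_y(\sqrt{\psi(y)}+|x-y|)$. Then
$G\ge\frac14\psi I\ge\sigma_0^2I$. For $x\in K_\lambda$,
\eqref{eq:psi} and Lemma~\ref{lem:quadratic} give
$\sqrt{\psi(x)}\lesssim\sqrt{\psi(y)}+|x-y|$ for all $y$, which proves~(i).
\end{proof}

\section{A Nash construction with a small exceptional set}
\label{sec:nash}

For vector-valued maps, let $\dd v\cdot\dd w$ be the symmetric part of
$(\langle\partial_kv,\partial_lw\rangle)$, and put
$\dd v^2=\dd v\cdot\dd v$. For a vector field $X$, put
$\sym DX=\frac12(\partial_kX_l+\partial_lX_k)$.

Fix a smooth map $W$, compactly supported in $\B_2$, which on $\B_{7/4}$ is
a positive multiple of $(x_k,x_kx_l)_{k\le l}$. There it is free: the
vectors $\partial_kW$ and $\partial_k\partial_lW$, $k\le l$, are linearly
independent. G\"unther's local perturbation theorem
\cite{Gunther89,Gunther91} gives $\theta_0>0$ with the following property.
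If $e$ is a smooth symmetric tensor supported in $\overline{\B}_1$ and
$\|e\|_{C^3}\le\theta_0$, then
\begin{equation}\label{eq:gunther}
 \dd(W+v)^2=\dd W^2+e\quad
 \text{for some } v\in C_c^\infty(\B_{3/2})\text{ with }\|v\|_{C^2}\le1.
\end{equation}

Consider a Whitney cover of $U=\{\rho>0\}$ and a function $\sigma>0$ on $U$
that varies by at most a factor two on each $4B_i$. Put
$\sigma_i=\sigma(x_i)$ and $W_i(x)=\sigma_i\rho_iW((x-x_i)/\rho_i)$. We take
$W$ so small that $\sum_i\dd W_i^2\le\sigma^2I/8$ always holds.

\begin{lemma}\label{lem:smooth}
Let $e\ge\sigma^2I$ be a smooth symmetric tensor on $U$ with
$\rho_i^k|D^ke|\le\kappa_i\sigma_i^2$ on $2B_i$ for $0\le k\le4$. Then
$e=\sum_i\dd Z_i^2$, where $Z_i\in C_c^\infty(2B_i;\R^{N_1(n)})$ and
\[
 |D^2Z_i|\le C\kappa_i^{c_1}\sigma_i/\rho_i,\qquad
 \rho_i^k|D^k(\dd Z_i^2)|\le C\kappa_i\sigma_i^2\quad(k\le4),
\]
with $c_1\ge1$. The same holds on a Riemannian manifold if each
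$B(x_i,\rho(x_i))$, rescaled to unit radius, is $C^5$-close to Euclidean in
normal coordinates.
\end{lemma}

\begin{proof}
Put $e'=e-\sum_l\dd W_l^2$. It suffices to realize
$\dd W_i^2+\varphi_i^2e'$ for each $i$. Rescale so that
$\rho_i=\sigma_i=1$. Then $e'\ge I/C$ and $\|e'\|_{C^4}\le C\kappa_i$ on
$\B_2$.

Choose a basis of the symmetric tensors consisting of squares of covectors,
with $I$ in the interior of its positive cone. On a ball of radius
$1/(C\kappa_i)$, a linear change of variables makes $e'$ close to $I$.
A partition of unity at this scale therefore gives
$\varphi_i^2e'=\sum_m\zeta_m^2\,\dd\ell_m^2$. Here the $\ell_m$ are linear,
$\|\zeta_m\|_{C^4}+|\dd\ell_m|\le C\kappa_i^c$, and the $\zeta_m$ fall into
$C(n)$ families with disjoint supports. Nash's twists \cite{Nash1954}
\[
 L^{-1}\zeta_m(\cos L\ell_m,\sin L\ell_m),
\]
with one coordinate plane for each family, induce
$\varphi_i^2e'+L^{-2}\sum_m\dd\zeta_m^2$. For a suitable $L=C\kappa_i^c$,
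the last term has $C^3$ norm at most $\theta_0$. Cancel it by
\eqref{eq:gunther}, and let $Z_i$ consist of the twists and $W+v$.
\end{proof}

The balls $2B_i$ also fall into $C(n)$ disjoint families. Summing within
each family combines the $Z_i$ into a single map, with target dimension
depending only on $n$.

The next lemma is a Lusin-type truncation, in the tradition of \cite{CZ},
in which the discarded part has a sign.

\begin{lemma}\label{lem:truncate}
Let $q>2n$ and $t>0$. Let $s\in W^{2,q}(\R^n)$ be a symmetric tensor with
$|Ds|\le tr$, where $r\ge0$ is a compactly supported $1$-Lipschitz function.
There are a function $0\le\rho\le r$ and a tensor $b\in W^{2,q}$ with
\begin{gather*}
 t\rho^2I\le b\le Ct\rho^2I,\qquad |Db|\le Ct\rho,\qquad
 |D^2(s-b)|\le Ct,\\
 \|D^2b\|_q+t|\{\rho>0\}|^{1/q}\le C\|D^2s\|_q.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\rho$ be the minimum of $r$ and the distance to the closed set
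$\{\cM(|D^2s|^{2n})\le t^{2n}\}$. The maximal inequality bounds
$|\{\rho>0\}|$. On each ball of a Whitney cover for $\rho$, the oscillation
of $Ds$ is at most $Ct\rho_i$. This follows from the hypothesis when
$\rho(x_i)=r(x_i)$, and from Morrey's inequality otherwise. Hence
$z=\sum_i\varphi_i^2R_{x_i}s$ converges in $W^{2,q}$, and on $\{\rho>0\}$
\[
 |z|\le Ct\rho^2,\qquad |Dz|\le Ct\rho,\qquad |D^2z-D^2s|\le Ct.
\]
Almost everywhere on $\{\rho=0\}$ we have $D^2z=0$ and $|D^2s|\le t$. Take
$b=z+Ct[\rho^2]I$ with $C$ large.
\end{proof}

\begin{lemma}\label{lem:product}
Let $q>n$ and $v,w\in C^{1,1}(\B_4)$, with $w$ supported in
$\overline{\B}_2$. Then $\dd v\cdot\dd w=s+\sym DX$, where $s,X$ are
supported in $\B_3$ and
\[
 \|s\|_{W^{2,q}}+\|X\|_{W^{2,q}}\le C\|v\|_{C^{1,1}}\|w\|_{W^{2,q}},\qquad
 \|X\|_{C^{1,1}}\le C\|v\|_{C^{1,1}}\|w\|_{C^{1,1}}.
\]
\end{lemma}

\begin{proof}
Put $T=\dd v\cdot\dd w$. G\"unther's identity \cite{Gunther91} reads
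$\Delta_0T=\sym DY+T'$, where
$Y=\langle\Delta_0v,Dw\rangle+\langle\Delta_0w,Dv\rangle$ and
$|T'|\le C|D^2v||D^2w|$. It holds in distributions by approximation. Set
$X'=(\Delta_0-1)^{-1}Y$ and $s'=(\Delta_0-1)^{-1}(T'-T)$. Then
$T=s'+\sym DX'$, and $s',X'$ satisfy the first estimate. Since
$W^{2,q}\subset C^1$, the tensor $\sym DX'=T-s'$ is Lipschitz. Each second
derivative of $X'$ is a linear combination of first derivatives of
$\sym DX'$, which gives the second estimate. For a cutoff $\chi$ equal to
one on $\B_2$, take $X=\chi X'$ and $s=\chi s'-\sym(D\chi\otimes X')$.
\end{proof}

Fix $q>2n$. A symmetric tensor $h\in W^{2,q}(\R^n)$ that vanishes outside
$\B_1$ is \emph{$(\lambda,\kappa)$-admissible} if
\[
 h\ge\kappa^{-1}(\tr h)I\ge0,\qquad |Dh|\le\lambda\sqrt{\tr h},\qquad
 \|D^2h\|_q\le\lambda^2.
\]
The sum of two such tensors is $(2\lambda,\kappa)$-admissible.

\begin{proposition}\label{prop:step}
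There are $N_2(n)$, $c_0(n)\ge1$ and $\kappa_0(n,q)$ with the following
property. Let $\kappa\ge\kappa_0$, let $h$ be $(\lambda,\kappa)$-admissible,
and let $f\in C^{1,1}(\R^n;\R^{N_2})$ satisfy $|D^2f|\le\lambda$. Then there
are $f'\in C^{1,1}(\R^n;\R^{N_2})$ and a
$(\kappa^{c_0}\lambda,\kappa)$-admissible tensor $b$ such that $f'=f$ on
$\{h=0\}$ and
\[
 (\dd f')^2=\dd f^2+h-b,\qquad |D^2f'|\le\kappa^{c_0}\lambda,\qquad
 |\{b\ne0\}|\le C\kappa^{-q}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} Dividing $f$ by a constant and $h$ by its
square, we may assume $\lambda=\kappa^{-c_1-2}$. Put $\eta=\kappa\lambda$
and $\sigma=(\tr h/\kappa)^{1/2}$. Then $\sigma$ is $\lambda$-Lipschitz and
$\sigma^2I\le h\le\kappa\sigma^2I$. Apply Lemma~\ref{lem:truncate} to $h$,
with $t=\eta^2$ and $r=\kappa^{-3/2}\sigma/\lambda$. It gives
$\rho_*$ and $b_*$ with $b_*\le C\kappa^{-1}\sigma^2I$ and
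$|\{\rho_*>0\}|\le C\kappa^{-2q}$. The tensor $h'=h-b_*$ satisfies
\[
 h'\ge\tfrac12\sigma^2I,\qquad |Dh'|\le C\eta\sigma,\qquad
 |D^2h'|\le C\eta.
\]
Take a Whitney cover of $U=\{\sigma>0\}$ for $\rho=\sigma$. For
$\mathsf q\in\{q,\infty\}$, define
\[
 \|z\|_{m,\mathsf q}=
 \sup_i\rho_i^{-m}\|z(x_i+\rho_i\,\cdot)\|_{W^{2,\mathsf q}(\B_4)}.
\]
For a family $z=(z_i)$, use $z_i$ in the $i$th term. The tensor
$\bar h=\sum_i\varphi_i^2h'(x_i)$ satisfies
$\|h'-\bar h\|_{2,\infty}\le C\eta$. Lemma~\ref{lem:smooth}, applied to
$\bar h-\sum\dd W_i^2\ge\sigma^2I/4$, gives
\[
 \bar h=\sum_i(\dd W_i^2+\dd Z_i^2),\qquad
 \|(Z_i)\|_{2,\infty}\le C\kappa^{c_1}.
\]

\emph{Step 2: the equation.} Choose successively linear isometries
$O_i,O_i'$ from the targets of $W_i,Z_i$ into $\R^{N_2}$. We require their
ranges to be orthogonal to each other, to the image of $Df(x_i)$, and to the
ranges already chosen for balls $4B_l$ that meet $4B_i$. This is possible
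for a fixed $N_2(n)$. The maps $\phi_i=O_i^{\mathsf T}(f-f(x_i))$ and
$\phi_i'=(O_i')^{\mathsf T}(f-f(x_i))$ vanish to first order at $x_i$, so
their $\|\cdot\|_{2,\infty}$ norms are at most $C\lambda$. For a family
$v=(v_i)$ with $v_i$ supported in $B_i$, set
\begin{equation}\label{eq:ansatz}
 f'=f+\sum_i\bigl(O_i(W_i+v_i)+O_i'Z_i\bigr).
\end{equation}
By orthogonality, $(\dd f')^2=\dd f^2+h'+\Phi(v)-E$ on $U$, where
\begin{align*}
 \Phi(v)&=\sum_i\bigl(2\,\dd W_i\cdot\dd v_i
     +\dd(2\phi_i+v_i)\cdot\dd v_i\bigr),\\
 E&=h'-\bar h-2\sum_i(\dd\phi_i\cdot\dd W_i+\dd\phi_i'\cdot\dd Z_i).
\end{align*}
Lemma~\ref{lem:product} gives $E=s_0+\sym DX_0$, with
$\|s_0\|_{2,q}+\|X_0\|_{3,q}+\|X_0\|_{3,\infty}\le\theta:=C/\kappa$.

The first term of $\Phi$ has a right inverse. Given $(s,X)$, let $w_i$ be
the pointwise solution of least norm of
\begin{equation}\label{eq:linear}
 2\langle\partial_kW_i,w_i\rangle=\varphi_i^2X_k,\qquad
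 2\langle\partial_k\partial_lW_i,w_i\rangle=-\varphi_i^2s_{kl}.
\end{equation}
Then $\sum_i2\,\dd W_i\cdot\dd w_i=s+\sym DX$. Since $W$ is free,
$\|w\|_{2,\mathsf q}\le C(\|s\|_{2,\mathsf q}+\|X\|_{3,\mathsf q})$.

\emph{Step 3: iteration with truncation.} Let $t_k=2^{-k}t_0$, where
$t_0=t_0(n,q)$ is small, and take $\kappa_0$ so large that $\theta$ and
$\eta$ are much smaller than $t_0$. Starting from $v^0=0$, we construct
\[
 E=\Phi(v^k)+\sum_{l<k}b_l+s_k+\sym DX_k
\]
with $\|v^k\|_{2,\infty}\le C\sum_{l<k}t_l$ and
\begin{equation}\label{eq:induction}
 \|s_k\|_{2,q}+\|X_k\|_{3,q}\le4^{-k}\theta,\qquad
 \|X_k\|_{3,\infty}\le t_k.
\end{equation}
Apply Lemma~\ref{lem:truncate} to each $\varphi_i^2s_k$, with $t=t_k$ and
$r$ the distance to the complement of $2B_i$. Its hypothesis holds because
$|D(\varphi_i^2s_k)|\le C4^{-k}\theta\rho_i$ on $B_i$. We obtain
$\rho_{k,i}$ and $b_{k,i}$, vanishing outside $2B_i$, with
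\begin{equation}\label{eq:badset}
 \|D^2b_{k,i}\|_q+t_k|\{\rho_{k,i}>0\}|^{1/q}
 \le C4^{-k}\theta|B_i|^{1/q}.
\end{equation}
Put $b_k=\sum_ib_{k,i}$, and solve \eqref{eq:linear} with the data
$(s_k-b_k,X_k)$. The solution $w$ satisfies $\|w\|_{2,\infty}\le Ct_k$ and
$\|w\|_{2,q}\le C4^{-k}\theta$. For $v^{k+1}=v^k+w$, the new error is
\[
 -\sum_i\dd(2\phi_i+2v_i^k+w_i)\cdot\dd w_i.
\]
The first factors have $\|\cdot\|_{2,\infty}$ norm at most $Ct_0$.
Lemma~\ref{lem:product} writes this error as $s_{k+1}+\sym DX_{k+1}$, with
both bounds in \eqref{eq:induction} multiplied by $Ct_0$. For small $t_0$
this factor is at most $1/4$, which closes the induction.

\emph{Step 4: the limit.} The families $v^k$ converge in
$\|\cdot\|_{2,\infty}$ to a family $v$. The map \eqref{eq:ansatz} satisfies
$|D^l(f'-f)|\le C\kappa^{c_1}\sigma^{2-l}$ for $l\le2$, so it is $C^{1,1}$
on $\R^n$. It induces $\dd f^2+h-b$, where $b=b_*+\sum_kb_k$. Put
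$\varsigma^2=\eta^2\rho_*^2+\sum_{k,i}t_k\rho_{k,i}^2$. Then
$\varsigma^2I\le b\le C\varsigma^2I$. Bounded overlap and the
Cauchy--Schwarz inequality give $|Db|\le C\varsigma$. Since
$\sum|B_i|\le C$, summing \eqref{eq:badset} gives $\|D^2b\|_q\le C$ and
$|\{b\ne0\}|\le C\kappa^{-q}$. Thus $b$ is $(C,C)$-admissible, and the
proposition holds with $c_0=2c_1+3$.
\end{proof}

\section{The local isometric map}
\label{sec:local}

We return to the setting of Section~\ref{sec:taylor}. Given $\beta>0$,
$q>2n$ and a large number $\lambda_1=\lambda_1(n,\bar p,\beta,q)$, define
\[
 \gamma=(2c_0+4)\beta,\qquad \lambda_{j+1}=\lambda_j^{1+\gamma},\qquad
 \kappa_j=\lambda_j^\beta,\qquad K_j=K_{\lambda_j}.
\]
We use Glaeser's inequality: if $z\ge0$ and $|D^2z|\le t$ on $\R^n$, then
$|Dz|^2\le2tz$.

\begin{lemma}\label{lem:decompose}
The tensor $G$ is a finite sum $\sum_{j\ge1}h_j$, where $h_j$ is
$(\kappa_j^3\lambda_j,\kappa_j^2)$-admissible and $h_{j+1}=0$ on $K_j$.
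\end{lemma}

\begin{proof}
The labels (i)--(iv) refer to Proposition~\ref{prop:taylor}. For
$x,y\in K_j$, property (iii) bounds the affine function $R_xG-R_yG$ by
$C\kappa_j\lambda_j^2|x-y|^2$ on $\B(x,|x-y|)$. Whitney's extension theorem
\cite[Chapter~VI]{Stein} therefore gives a tensor $G_j$ with the same
$1$-jet as $G$ on $K_j$ and $|D^2G_j|\le C\kappa_j\lambda_j^2$. Let $d_j$ be
the Euclidean distance to $K_j$, and put
\[
 t_0=\tfrac12[\sigma_0^2],\quad L_0=0,\qquad
 t_j=\kappa_j^4\lambda_j^2[d_j^2],\quad L_j=G_j-2t_jI\quad(j\ge1).
\]
For $i\ge0$ we have
\begin{equation}\label{eq:barrier}
 G-L_i\ge t_iI\ \text{ on }\R^n,\qquad
 |G-L_i|\le C\kappa_lt_i\ \text{ on }K_l\text{ for all }l>i.
\end{equation}
For $i=0$ this follows from $G\ge\sigma_0^2I$ and (i). For $i\ge1$, apply
(ii) and (iv) at a nearest point of $K_i$.

Starting from $(P_0,m_0)=(L_0,t_0)$, define
\[
 (P_j,m_j)=(1-\chi_j)(P_{j-1},m_{j-1})+\chi_j(L_j,t_j),\qquad
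 h_j=P_j-P_{j-1}.
\]
Here $\chi_j=\chi(t_j/m_{j-1})$ where $m_{j-1}>0$, and $\chi_j=0$ elsewhere.
The fixed cutoff $0\le\chi\le1$ equals one near zero and vanishes on
$[1/8,\infty)$. At each point $(P_j,m_j)$ is a convex combination of the
pairs $(L_i,t_i)$ with $i\le j$. It therefore satisfies \eqref{eq:barrier}
for $l>j$, with the same constant. Also $0\le m_j\le m_{j-1}$, and $m_j=0$
on $K_j$. Thus $h_j$ vanishes outside $\B_1$, $h_{j+1}$ vanishes on $K_j$,
and $P_j=G$ for large $j$.

Assume inductively that $|D^2P_{j-1}|$ and $|D^2m_{j-1}|$ are at most
$\lambda_j^2$. Write $m=m_{j-1}$, $\lambda=\lambda_j$, $\kappa=\kappa_j$ and
$Y=G_j-P_{j-1}$. Then $\sqrt m$ is $\lambda$-Lipschitz and
$|D^2Y|\le C\kappa\lambda^2$. At a point $y\in K_j$ with $m(y)>0$, we have
$mI\le Y\le C\kappa mI$. Moreover,
\[
 0\le(G-P_{j-1})(z)=Y(y)+DY(y)(z-y)+R_yG(z)-R_yP_{j-1}(z).
\]
Use (iii) on the ball of radius $\sqrt{m(y)}/\lambda$ about $y$. For each
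unit vector $\xi$, it bounds the $L^{1/3}$ mean of the negative part of the
linear function $DY(y)(z-y)(\xi,\xi)$ by $C\kappa m(y)$. Hence
$|DY(y)|\le C\kappa\lambda\sqrt{m(y)}$.

Now suppose $m(x)>0$ and $t_j(x)\le m(x)/8$. A nearest point $y\in K_j$
satisfies $|x-y|\le\sqrt{m(x)}/(\kappa^2\lambda)$. Therefore
$m(y)=(1+O(\kappa^{-2}))m(x)$ and $|Y(x)-Y(y)|\le Cm(x)/\kappa$. At $x$ we
obtain
\[
 \tfrac14mI\le Y-2t_jI\le C\kappa mI,\qquad |DY|\le C\kappa\lambda\sqrt m.
\]
Since $h_j=\chi_j(Y-2t_jI)$, this proves
$h_j\ge\kappa^{-2}(\tr h_j)I\ge0$. On the same set
$|D^k\chi_j|\le C(\kappa^2\lambda/\sqrt m)^k$ for $k\le2$, and so
\[
 |D^kh_j|+|D^k(m_j-m)|\le C\kappa m\,(\kappa^2\lambda/\sqrt m)^k.
\]
Both differences are therefore $C^{1,1}$ on $\R^n$, with second derivatives
at most $C\kappa^5\lambda^2$. This closes the induction. Glaeser's
inequality, applied to $h_j(\xi,\xi)$, supplies the gradient bound required
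for admissibility.
\end{proof}

\begin{proposition}\label{prop:local}
Let $0<p<\bar p$ and $\bar p\ge2$, and let $\delta$ be small in terms of
$n,p,\bar p$. For every $\vartheta>0$ there is a smooth map
$\tilde f:M\to\R^{N_3(n)}$, supported in the coordinate ball $\B_2$, with
\[
 \|\dd\tilde f^2-\psi g\|_{C^4(\B_2)}\le\vartheta,\qquad
 \int|\nabla^2\tilde f|^p\,\dd\Vol\le C\cE.
\]
The constant $C$ depends only on $n,p,\bar p$.
\end{proposition}

\begin{proof}
We may assume $p\ge1$ and $\vartheta\le1$. Fix $p_1\in(p,\bar p)$ and
$Q>\max\{n,2c_1p_1\}$. Choose $\beta$, and then $q>2n$, so that
\[
 p_1(1+\gamma)^2<\bar p,\qquad p(1+\beta)<p_1-\beta,\qquad
 Q(1+\gamma)^2<2\beta q.
\]

\emph{Step 1: an exact Sobolev solution.} Start with $f_0=0$ and $b_0=0$.
Apply Proposition~\ref{prop:step} to $f_{j-1}$ and $h_j+b_{j-1}$, with
parameters $(2\kappa_j^3\lambda_j,\kappa_j^2)$. It gives $f_j$ with
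$|D^2f_j|\le\lambda_{j+1}$ and a $(\lambda_{j+1},\kappa_j^2)$-admissible
remainder $b_j$. So the process continues for all $j$, and
\[
 \dd f_j^2=h_1+\dots+h_j-b_j.
\]
The difference $f_j-f_{j-1}$ vanishes outside
$U_j=\{h_j+b_{j-1}\ne0\}\subset\B_1$. For $j\ge2$,
\[
 |U_j|\le C\cE\lambda_{j-1}^{-\bar p}+C\lambda_{j-1}^{-2\beta q},
\]
and the first term is absent for large $j$. Since
$\lambda_{j+1}=\lambda_{j-1}^{(1+\gamma)^2}$, the maps $f_j$ converge in
$W^{2,Q}\subset C^1$ to a map $f$ with $\dd f^2=G$. Almost every point lies
in only finitely many $U_j$. Considering the last of them gives
\begin{equation}\label{eq:sobolev}
 \int|D^2f|^{p_1}\,\dd y\le\sum_j\lambda_{j+1}^{p_1}|U_j|\le C\cE.
\end{equation}

\emph{Step 2: smoothing.} Choose a smooth function $\Theta\ge1$ on $\R^n$
with $\|\Theta-1-|D^2f|\|_{L^Q(\B_2)}\le1$. Let $f_\ell$ and $G_\ell$ be the
convolutions with a nonnegative mollifier of radius $\ell$, and put
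$\Omega_\ell(x)^2=\fint_{\B(x,2\ell)}|D^2f|^2$. Jensen's inequality gives
$V:=G_\ell-\dd f_\ell^2\ge0$. The tensor $V$ is unchanged when an affine map
is subtracted from $f$. Hence the Poincar\'e inequality gives
\[
 |D^kV(x)|\le C\ell^{2-k}\fint_{\B(x,\ell)}|D^2f|^2\qquad(k\le4).
\]
Put $\zeta=(4-|x|^2)_+$, $\sigma=\ell\Theta\zeta^3$ and
$\rho=\min\{\ell,\zeta/4\}$. For small $\ell$, Lemma~\ref{lem:smooth}
applies to $e=V+\sigma^2I$ on $\B_2$. Its constants $\kappa_i$ are at most
$C(1+\Omega_\ell/\Theta)^2$ throughout $2B_i$, because $\zeta\ge1$ near the
support of $V$. Since $\sigma/\rho\le C\Theta$, the resulting maps satisfy
\[
 |D^2Z_i|\le C\Theta(1+\Omega_\ell/\Theta)^{2c_1}
 \le C\Theta+C(\Omega_\ell-\Theta)_+^{2c_1}.
\]
As $\ell\to0$ we have $\Omega_\ell\to|D^2f|$ in $L^Q$, so
$\|(\Omega_\ell-\Theta)_+\|_Q\le2$ for small $\ell$.

Let $\tilde f$ consist of $f_\ell$ and the combination of finitely many
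$Z_i$, say those with $i\le i_1$. It is smooth, is supported in $\B_2$, and
satisfies $\int|D^2\tilde f|^{p_1}\dd y\le C\cE$. Furthermore,
\[
 \dd\tilde f^2-G=(G_\ell-G)+\ell^2\Theta^2\zeta^6I-\sum_{i>i_1}\dd Z_i^2.
\]
The first two terms tend to zero in $C^4$ with $\ell$. Near
$\partial\B_2$, each $\dd Z_i^2$ has $C^4$ norm
$O(\sigma_i^2\rho_i^{-4})=O(\zeta(x_i)^2)$. Choosing $\ell$ and then $i_1$
makes the error at most $\vartheta$.

\emph{Step 3: intrinsic norms.} The chain rule gives
$|\nabla^2\tilde f|\le C|D^2\tilde f|+|D\tilde f||\nabla^2u|$, and
$|D\tilde f|^2\le C(1+|G|)$. By parts (i) and (v) of
Proposition~\ref{prop:taylor}, for $\lambda\ge\lambda_0$,
\[
 \Vol\{|\nabla^2\tilde f|>C\lambda^{1+\beta}\}
 \le\Vol(\B_2\setminus K_\lambda)
 +\lambda^\beta|\{|D^2\tilde f|>\lambda\}|
 \le C\cE\lambda^{\beta-p_1}.
\]
The choice of $\beta$ makes this sufficient for the $L^p$ bound.
\end{proof}

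\section{The embedding of the complete manifold}
\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
If $p<2$, replace $\bar p$ by $2$. Lemma~\ref{lem:energy} then bounds $\cE$
with no curvature term, and all scalar curvature integrals below can be
deleted. Take $\delta\le10^{-3}$ as in Proposition~\ref{prop:local}.

Locally finite sums of bump functions with small coefficients give smooth
positive functions on $M$ that are arbitrarily small in the strong $C^5$
topology. Choose such a function $\zeta$, with its first five derivatives
bounded by one, and put $g'=(1-\zeta^2)g$. If $\zeta$ is small enough, then
$g'$ is complete and
\[
 \Ric_{g'}\ge-n,\qquad |\Scal_{g'}|\le|\Scal_g|+1,\qquad
 \dd\Vol_{g'}\ge(1-\delta)\,\dd\Vol_g.
\]
We may also assume that the two connections differ by at most one, and that
a Whitney cover for $\rho=\zeta$ satisfies the hypothesis of
Lemma~\ref{lem:smooth}. Write $B'$ for $g'$-balls; the function $r_\delta$
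still refers to $g$. Every ball $B'(o,r_\delta(o))$ satisfies the
assumptions of Section~\ref{sec:taylor} for the metric $g'$.

Choose points $o_i$ and put $\ell_i=\delta r_\delta(o_i)$, so that the balls
$B'(o_i,\ell_i/4)$ cover $M$ and the balls $B'(o_i,\ell_i/20)$ are disjoint.
Since $r_\delta$ is Lipschitz, volume comparison shows that each
$B'(o_i,40\ell_i)$ meets at most $C(n)$ of the others. By
\cite[Theorem~6.33]{CC96} there are smooth cutoffs $\chi_i$, equal to one on
$B'(o_i,\ell_i/4)$ and supported in $B'(o_i,\ell_i/2)$, with
$\ell_i|\nabla\chi_i|+\ell_i^2|\Delta_{g'}\chi_i|\le C$. The functions
$\psi_i=\chi_i^2/\sum_l\chi_l^2$ sum to one and satisfy \eqref{eq:psi} for
the metric $\ell_i^{-2}g'$.

Apply Proposition~\ref{prop:local} and Lemma~\ref{lem:energy} to this
metric, and scale back. We obtain smooth maps $f_i$, supported in
$B'(o_i,3\ell_i)$, such that $\dd f_i^2-\psi_ig'$ is as small as we wish in
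$C^4$ and
\begin{equation}\label{eq:piece}
 \int|\nabla^2f_i|^p\le
 C\int_{B'(o_i,30\ell_i)}\bigl(r_\delta^{-p}+|\Scal|^{\bar p/2}\bigr).
\end{equation}
Here we have returned to the metric $g$. This only changes $C$, because
$|\dd f_i|\le C$ and $r_\delta\le1$. Dividing the supports into $C(n)$
disjoint families combines the $f_i$ into one map $F_1$ with
$\dd F_1^2=\sum_i\dd f_i^2$.

Let $\iota:M\to\R^{2n+1}$ be a smooth embedding. For any smooth function
$\zeta_0>0$, the map $F_0=\zeta_0\cdot(1,\iota)$ is again an embedding,
since $\iota$ is recovered by dividing by the first coordinate. For a
suitable $\zeta_0$, it is arbitrarily small in the strong $C^5$ topology.
We can therefore arrange that $|\nabla^2F_0|\le1$ and that
\[
 e=g-\dd F_0^2-\dd F_1^2
\]
is so close to $\zeta^2g$ that $e\ge\zeta^2g/4$ and
$\zeta^k|\nabla^ke|\le C\zeta^2$ for $k\le4$. Lemma~\ref{lem:smooth}, with
$\rho=\zeta$ and $\sigma=\zeta/2$, gives a smooth map $F_2$ with
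$\dd F_2^2=e$ and $|\nabla^2F_2|\le C$.

The map $F=(F_0,F_1,F_2)$ is a smooth isometric embedding, and its target
dimension depends only on $n$. Summing \eqref{eq:piece} over the supports
that meet $B(x,1)$ gives \eqref{eq:upper}.
\end{proof}

\section{The critical exponents and further consequences}
\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In cases (a) and (b) the scalar curvature term in \eqref{eq:upper} is
absent, and in cases (c) and (d) it is bounded. By \eqref{eq:gauss} it
remains to bound $\int_{B(x,1)}r_\delta^{-p}$. In case (d), Anderson's
harmonic radius estimate \cite{Anderson} bounds $r_\delta$ from below.
In cases (b) and (c) the bound is a form of the estimates in
\cite{CN13,CN15}. We give a standard covering argument that includes~(a).

Let $k=1,2,4$ in cases (a), (b), (c), respectively. We claim that there is
$\eta>0$ such that, for every ball $B(x,s)$ with $s\le1$, the set
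$\{y\in B(x,s):r_\delta(y)<\eta s\}$ is covered by finitely many balls with
radii $s_i\le s/2$ and
\[
 \sum_is_i^{n-p}\le\tfrac12s^{n-p}.
\]
Otherwise, rescale a sequence of counterexamples with $\eta\to0$ to unit
radius and pass to a pointed limit $X$. If the sequence collapses, which is
possible only in (a), then $\dim_HX\le n-1$ \cite{CC97}. In that case let
$\Sigma$ be the closed unit ball of $X$. If it does not collapse, the
singular set has dimension at most $n-k$ \cite{CC97,CN15}, and is empty when
$n<k$. By volume convergence and the Bishop--Gromov inequality, each regular
point has an open neighborhood near which $r_\delta/s$ stays bounded below
along the sequence. In that case let $\Sigma$ be the closed unit ball with
these neighborhoods removed.

In both cases $\Sigma$ is compact, and it is either empty or of dimension
less than $n-p$. So it has a finite cover by open balls for which
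$\sum s_i^{n-p}$ is as small as we wish. The rest of the closed unit ball
lies in finitely many of the neighborhoods. Transferring the cover to the
sequence gives a contradiction and proves the claim.

Apply the claim to $B(x,1)$, then to each ball of the cover, and so on. The
balls of generation $m$ have radii at most $2^{-m}$ and satisfy
$\sum s_i^{n-p}\le2^{-m}$. Every $y\in B(x,1)$ lies in a ball of some
generation with $r_\delta(y)\ge\eta s_i$. Hence
$\int_{B(x,1)}r_\delta^{-p}\le C\eta^{-p}\sum_m2^{-m}$.
\end{proof}

\begin{proposition}\label{prop:sharp}
There is no uniform bound for $\int_{B(x,1)}|H|^p$, even among $C^2$
isometric immersions of arbitrary codimension, under hypothesis (a) with
$p>1$, under (b) with $p=2$, or under (c) with $p=4$ and $n\ge4$.
Here $v=v(n)$ is a small constant.
\end{proposition}

\begin{proof}
By \eqref{eq:lower} it suffices to make $\int_{B(x,1)}r_\delta^{-p}$
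arbitrarily large. The product of $\R^{n-1}$ with a circle of length $t$ has
$r_\delta\le Ct$, so the integral is at least $C^{-1}t^{1-p}$. This
treats~(a).

For (b), round off the two-dimensional cone of angle $\pi$ at scales
$t\to0$, keeping the curvature nonnegative, and multiply by $\R^{n-2}$.
For (c), scale down the Eguchi--Hanson metric and multiply by $\R^{n-4}$.
Each family is noncollapsed. It converges to a space whose singular set is
a flat factor of codimension $p$, along which the volume density is $1/2$.
Thus $\limsup r_\delta$ is at most the distance to that factor. The
$(-p)$th power of this distance is not locally integrable, and Fatou's lemma
completes the proof.
\end{proof}

The target dimension and the constants are uniform, so the embeddings pass
to limits.

\begin{corollary}\label{cor:limit}
Let $X$ be a pointed Gromov--Hausdorff limit of complete $n$-manifolds with
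$\Ric\ge-(n-1)$ whose unit balls have volume at least $v$. For $1<p<2$ there
is a $1$-Lipschitz map $F:X\to\R^{N(n)}$ such that $\dd F^2$ equals the
Riemannian metric of $X$ almost everywhere and
\[
 \sup_{x\in X}\int_{B(x,1)}|\Delta F|^p\,\dd\mathcal H^n\le C(n,v,p).
\]
\end{corollary}

\begin{proof}
After translations, the embeddings $F_k$ of Corollary~\ref{cor:main}(b)
subconverge locally uniformly to a $1$-Lipschitz map $F$. Suppose that
locally uniformly Lipschitz functions converge and have Laplacians locally
bounded in $L^p$. Then the Laplacians converge weakly to the Laplacian of
the limit, because Lipschitz test functions on $X$ can be approximated
strongly in $W^{1,2}$ along the sequence \cite{AH}. Applied to $F_k$, this
gives the bound for $\Delta F$. Applied to the identity
$\Delta|F_k|^2=2n+2\langle F_k,\Delta F_k\rangle$, it gives
$\tr\dd F^2=n$ almost everywhere. Since $\dd F^2\le g_X$ and almost every
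tangent space has dimension $n$, we have $\dd F^2=g_X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} L.~Ambrosio and S.~Honda, \emph{New stability results for
sequences of metric measure spaces with uniform Ricci bounds from below},
Measure Theory in Non-Smooth Spaces, De Gruyter Open, 2017, 1--51.

\bibitem{AHPT} L.~Ambrosio, S.~Honda, J.~W. Portegies and D.~Tewodrose,
\emph{Embedding of $\mathrm{RCD}^*(K,N)$ spaces in $L^2$ via
eigenfunctions}, J. Funct. Anal. \textbf{280} (2021), 108968.

\bibitem{Anderson} M.~T. Anderson, \emph{Convergence and rigidity of
manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102} (1990),
429--445.

\bibitem{BBG} P.~B\'erard, G.~Besson and S.~Gallot, \emph{Embedding
Riemannian manifolds by their heat kernel}, Geom. Funct. Anal. \textbf{4}
(1994), 373--398.

\bibitem{Caffarelli} L.~A. Caffarelli, \emph{Interior a priori estimates for
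solutions of fully non-linear equations}, Ann. of Math. \textbf{130} (1989),
189--213.

\bibitem{CZ} A.~P. Calder\'on and A.~Zygmund, \emph{Local properties of
solutions of elliptic partial differential equations}, Studia Math.
\textbf{20} (1961), 171--225.

\bibitem{CC96} J.~Cheeger and T.~H. Colding, \emph{Lower bounds on Ricci
curvature and the almost rigidity of warped products}, Ann. of Math.
\textbf{144} (1996), 189--237.

\bibitem{CC97} J.~Cheeger and T.~H. Colding, \emph{On the structure of
spaces with Ricci curvature bounded below.~I}, J. Differential Geom.
\textbf{46} (1997), 406--480.

\bibitem{CJN} J.~Cheeger, W.~Jiang and A.~Naber, \emph{Rectifiability of
singular sets of noncollapsed limit spaces with Ricci curvature bounded
below}, Ann. of Math. \textbf{193} (2021), 407--538; arXiv:1805.07988.

\bibitem{CN13} J.~Cheeger and A.~Naber, \emph{Lower bounds on Ricci
curvature and quantitative behavior of singular sets}, Invent. Math.
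\textbf{191} (2013), 321--339.

\bibitem{CN15} J.~Cheeger and A.~Naber, \emph{Regularity of Einstein
manifolds and the codimension $4$ conjecture}, Ann. of Math. \textbf{182}
(2015), 1093--1165.

\bibitem{ChengA} H.~Cheng, \emph{A counterexample to Yau's
bounded-mean-curvature embedding question}, arXiv:2610.00153.

\bibitem{ChengB} H.~Cheng, \emph{Bounded curvature manifolds without
Euclidean isometric immersions of bounded mean curvature},
arXiv:2609.19168.

\bibitem{Colding} T.~H. Colding, \emph{Ricci curvature and volume
convergence}, Ann. of Math. \textbf{145} (1997), 477--501.

\bibitem{Gunther89} M.~G\"unther, \emph{Zum Einbettungssatz von J.~Nash},
Math. Nachr. \textbf{144} (1989), 165--187.

\bibitem{Gunther91} M.~G\"unther, \emph{Isometric embeddings of Riemannian
manifolds}, Proceedings of the International Congress of Mathematicians
(Kyoto, 1990), Math. Soc. Japan, 1991, 1137--1143.

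\bibitem{Honda} S.~Honda, \emph{Isometric immersions of RCD spaces},
arXiv:2005.01222.

\bibitem{JN} W.~Jiang and A.~Naber, \emph{$L^2$ curvature bounds on
manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021),
107--222.

\bibitem{Li} P.~Li, \emph{Geometric Analysis}, Cambridge University Press,
2012.

\bibitem{Nash1954} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math.
\textbf{60} (1954), 383--396.

\bibitem{Nash1956} J.~Nash, \emph{The imbedding problem for Riemannian
manifolds}, Ann. of Math. \textbf{63} (1956), 20--63.

\bibitem{Petrunin} A.~Petrunin, \emph{Tubed embeddings}, arXiv:2402.16195.

\bibitem{Portegies} J.~W. Portegies, \emph{Embeddings of Riemannian
manifolds with heat kernels and eigenfunctions}, Comm. Pure Appl. Math.
\textbf{69} (2016), 478--518.

\bibitem{Stein} E.~M. Stein, \emph{Singular Integrals and Differentiability
Properties of Functions}, Princeton University Press, 1970.

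\bibitem{Yau1982} S.-T. Yau, \emph{Problem section}, Seminar on Differential
Geometry, Ann. of Math. Stud. \textbf{102}, Princeton University Press,
1982, 669--706.

\bibitem{Yau2000} S.-T. Yau, \emph{Review of geometry and analysis}, Asian
J. Math. \textbf{4} (2000), 235--278.

\bibitem{ScalPre} \emph{Integral of scalar curvature under volume
non-collapse}, preprint, arXiv:2612.20365.

\end{thebibliography}
\end{document}
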